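\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\setlist[enumerate]{label=(\roman*),wide}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\gl}{\mathfrak{gl}}
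\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\univ}{\mathrm{univ}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}

\title[Congruence ideals and adjoint Selmer groups]{Congruence ideals of Hida families and adjoint Selmer groups in the presence of trivial zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Wiles--Hida formula expresses the congruence ideal of an ordinary eigenform, or of a Hida family, in terms of its adjoint Selmer group. Its proof uses that the Hecke algebra is a complete intersection, which can fail when the residual representation is not $p$-distinguished, notably at trivial zeros. Under the Taylor--Wiles hypothesis we show that the formula holds nevertheless, for Hilbert modular forms and for unitary groups in at most three variables, with no local condition other than ordinarity. For unitary groups of arbitrary rank we show that the congruence ideal always bounds the Selmer group from above. The proof applies Grothendieck's residue theorem to the moduli space of ordinary flags. As an application, for every CM field we determine the congruence ideal of a CM family in terms of the anti-cyclotomic Iwasawa module, as predicted by Hida and Tilouine.
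\end{abstract}

\maketitle

\section*{Introduction}

Congruences between ordinary automorphic forms are expected to be governed by adjoint Selmer groups. Given a character $\lambda$ of a Hecke algebra, one has the congruence ideal $C^0_\lambda$ and the cotangent module $C^1_\lambda=\ker(\lambda)/\ker(\lambda)^2$. An $R=\T$ theorem makes the latter dual to a Selmer group, and by the numerical criterion of Wiles \cite{Wi} and Lenstra the two invariants have the same size exactly when the Hecke algebra is a complete intersection. This is how Wiles and Hida \cite{Hi-book} compute $C^0_\lambda$ for $\GL_2$, and Hida--Tilouine \cite{HT20} in higher rank. The residual representation is there assumed to be \emph{$p$-distinguished}: the characters occurring in its restriction to a decomposition group above $p$ are distinct.

Without this assumption the method breaks down. Ordinarity is no longer a deformation condition, and the rings which replace the ordinary deformation ring need not be Gorenstein \cite{Sn,CG}. Betina and Dimitrov \cite{BD} studied the case of a CM family for $\GL_2/\Q$ at a trivial zero of the Katz $p$-adic $L$-function. They found that $C^1_\lambda$ is too large, and yet that $C^0_\lambda$ has the order of vanishing conjectured by Hida--Tilouine \cite{HT93}, provided that a certain $\mathscr L$-invariant is non-zero. Their method is to compute the local ring of the eigencurve. Leading term formulas at such zeros have since been obtained in \cite{BS,CH,BH}, and the non-vanishing of the $\mathscr L$-invariant follows from the $p$-adic Schanuel conjecture, of which OpenAI has announced a proof (see \cite{Bl}). These results concern the trivial zeros of CM families. Our aim is to explain in general why the Selmer group still computes $C^0_\lambda$, for all families and all individual eigenforms, integrally and without any input from transcendence theory.

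Let $F$ be a totally real field, $S$ a finite set of finite places containing the set $S_p$ of those above $p$, and $\cO$ the ring of integers of a large $p$-adic field. We consider either Hilbert modular forms over $F$, in which case $n=2$, or polarized automorphic representations of $\GL_n$ over a CM quadratic extension $K$ of $F$, that is, forms on unitary groups. We fix the residual representation $\bar\rho$ of an ordinary form and assume the usual Taylor--Wiles hypothesis (TW) of \S\ref{setting}, which includes $p\geqslant 2(n+1)$. Let $\T$ be the corresponding component of Hida's nearly ordinary Hecke algebra, with arbitrary level at $S$. It is finite over the weight algebra $\Lambda$.

By a \emph{family} we mean a homomorphism $\lambda:\T\to\II$ to a normal domain, finite over $\Lambda$, such that the image of $\Spec\II$ in $\Spec\Lambda$ contains an arithmetic weight. This includes Hida families of maximal dimension, families of parallel weight, and single eigenforms ($\II=\cO$). For a height one prime $\gP$ of $\II$ let $\Sel_\gP(\lambda)$ be Greenberg's Selmer group of the adjoint representation with coefficients in $\mathrm{Frac}(\II)/\II_\gP$, with no condition at $S\setminus S_p$ (Definition~\ref{def-sel}).

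\begin{theoremletter}\label{thmA}
Assume that $n\leqslant 3$. For every family $\lambda$ and every height one prime $\gP$,
\[\ord_\gP(C^0_\lambda)=\length\Sel_\gP(\lambda).\]
If the ordinary flags of $\lambda$ are defined over $\II$, then moreover $C^0_\lambda$ is principal.
\end{theoremletter}

For a single eigenform this says that the congruence module $\cO/C^0_\lambda$ and the adjoint Selmer group have the same order. In arbitrary rank we obtain the upper bound for the Selmer group, which is the inequality that usually requires either a complete intersection or an Euler system.

\begin{theoremletter}\label{thmB}
For every $n$, every family $\lambda$ and every height one prime $\gP$,
\[\ord_\gP(C^0_\lambda)\geqslant\length\Sel_\gP(\lambda).\]
Equality holds if, for each $v\in S_p$, at most one of the $n$ characters of the decomposition group at $v$ is repeated modulo $\gP$, and it occurs at most three times.
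\end{theoremletter}

It follows that congruence ideals have the trivial zeros one expects. For instance, if the Galois representation is scalar modulo $\gP$ at $r$ places above $p$, then $\ord_\gP(C^0_\lambda)\geqslant r\cdot n(n-1)/2$ (see Corollary~\ref{trivial-zeros}).

Now let $K/F$ be a CM extension with a $p$-ordinary CM type, and let $\psi$ be a finite order Hecke character of $K$. Denote by $\Theta_\psi$ the CM family of Hilbert modular forms attached to $\psi$, by $X_\psi$ the corresponding $S$-imprimitive anti-cyclotomic Iwasawa module, and by $h_S^-$ the relevant relative ray class number (see \S\ref{cm}).

\begin{theoremletter}\label{thmC}
Assume that $p\geqslant 7$ and that $\mathrm{Ind}_K^F\bar\psi$ is absolutely irreducible over $F(\mu_p)$. Then the congruence ideal of $\Theta_\psi$ equals $h_S^-\cdot\mathrm{char}(X_\psi)$.
\end{theoremletter}

Thus the conjecture of Hida and Tilouine on the congruence power series, in its $S$-imprimitive form, is equivalent to the anti-cyclotomic Main Conjecture, which for $F=\Q$ is known in the cases covered by Rubin \cite{Ru}. Earlier results of this kind, due to Mazur--Tilouine \cite{MT} and Hida \cite{Hi-AMC}, assume $p$-distinguishedness; see also \cite{HT94} for one divisibility.

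We now outline the proofs. Following Kisin and Geraghty \cite{Ge}, we work with the scheme $\cX$ of deformations of $\bar\rho$ endowed with an ordinary flag at each $v\in S_p$. Automorphy lifting theorems show that $\cX$ is proper over $\Lambda$ and generically equal to $\Spec\T$, although its closed fibre may be a whole flag variety. We prove that $\cX$ is cut out by the expected number of equations and that its virtual canonical bundle is \emph{globally generated} (Proposition~\ref{equations}). The Selmer group is measured by the Jacobian determinant $J$ of these equations (\S\ref{tangent}). For a section $\sigma$ of the canonical bundle and a Hecke operator $t$, the residue theorem states that the sum of $t\sigma/J$ over all the eigenforms of a given weight is integral. Taking for $t$ an operator which isolates $\lambda$, and for $\sigma$ a section which is a generator at $\lambda$, we find that $J$ divides $C^0_\lambda$.

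This is an arithmetic version of the way in which Griffiths and Harris \cite{GH} deduce the Cayley--Bacharach property from residues. When $\cX$ is finite it reduces to Tate's computation of the different, on which the classical numerical criterion rests. For the opposite inequality we add the coordinates of the flags to the generators of $\ker(\lambda)$ before taking Fitting ideals, an idea borrowed from the work \cite{DKSW} of Dasgupta, Kakde, Silliman and Wang on Ribet's method. The failure of the complete intersection property caused by primes away from $p$ has been studied by other means in \cite{BKM}.

Let us also say what is not proved here. For $n\geqslant 4$ we obtain equality only under the condition in Theorem~\ref{thmB}, and we do not expect it in general (Remark~\ref{rank4}). We do not treat residually reducible representations, and we do not prove new relations with $p$-adic $L$-functions. At primes $\gP$ modulo which the local characters remain distinct, our argument amounts to the classical one.

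\section{Galois deformations}\label{deformation}

\subsection{Setting}\label{setting}
Let $k$ be the residue field of $\cO$. Put $d=[F:\Q]$ and $N=n(n-1)/2$. For $v\in S_p$ put $d_v=[F_v:\Q_p]$ and let $I_v\subset\Gamma_v$ be the inertia and decomposition groups. We treat two cases together.

\begin{itemize}[wide]
\item[(H)] Here $n=2$, $\Gamma$ is the Galois group of the maximal extension of $F$ unramified outside $S$ and $\infty$, and $\bar\rho:\Gamma\to\GL_2(k)$. We fix a totally odd de Rham character $\mu$ lifting $\det\bar\rho$ and consider deformations of determinant $\mu$. Put $\gh=\mathfrak{sl}_2$ and $e=1$.
\item[(U)] Here $K/F$ is a CM quadratic extension in which the places of $S$ split, $\Gamma$ is the Galois group over $F$ of the maximal extension of $K$ unramified outside $S$, and $\bar\rho:\Gamma\to\mathcal G_n(k)$, where $\mathcal G_n=(\GL_n\times\GL_1)\rtimes\Gal(K/F)$ is the group of \cite[\S2.1]{CHT}. We fix a totally odd de Rham lift $\mu$ of the multiplier of $\bar\rho$ and consider deformations of multiplier $\mu$. Put $\gh=\gl_n$ and $e=n$. Choosing a place of $K$ above $v$, we view the restriction of a deformation to $\Gamma_v$ as $\GL_n$-valued.
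\end{itemize}
In both cases $\Gamma$ acts on $\gh$ by the adjoint action, $\dim\gh=e+2N$, and the $(-1)$-eigenspace of any complex conjugation has dimension $e+N$. We assume throughout:
\begin{itemize}[wide]
\item[(TW)] One has $p\geqslant 2(n+1)$, and $\bar\rho$ is the reduction of the representation, with determinant or multiplier $\mu$, attached to a regular algebraic cuspidal automorphic representation which is (nearly) ordinary at $p$. In case (H), $\bar\rho$ is absolutely irreducible over $F(\mu_p)$. In case (U), it is absolutely irreducible over $K(\mu_p)$ and $\mu_p\not\subset K$.
\end{itemize}
In particular $\rH^0(\Gamma,\gh_k)=\rH^0(\Gamma,\gh_k^*(1))=0$, and there is a universal deformation $\rho$ over a ring $R^{\univ}$.

\subsection{The moduli space of ordinary flags}
For $v\in S_p$ let $\bar\chi_{v,1},\dots,\bar\chi_{v,n}$ be the reductions of the characters on the graded pieces of the ordinary filtration of the representation in (TW). Let $\chi_{v,i}$ be their universal deformations, subject to $\chi_{v,1}\chi_{v,2}=\mu$ in case (H). The weight algebra $\Lambda$ is the universal deformation ring of their restrictions to the groups $\cO_{F_v}^\times$. The characters themselves take values in a power series ring $\Lambda[[u]]$ in $e|S_p|$ variables.

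Normalize class field theory so that the cyclotomic character is the norm on $\cO_{F_v}^\times$. A weight $\Lambda\to\overline\Q_p$ is \emph{arithmetic} if on an open subgroup of each $\cO_{F_v}^\times$ it sends $\chi_{v,i}$ to $\prod_\sigma\sigma^{a_{\sigma,i}}$, for integers $a_{\sigma,1}>\dots>a_{\sigma,n}$. These weights are Zariski dense, and $\Lambda[1/p]$ is regular of dimension $de$.

Let $\Fl=\prod_{v\in S_p}\Fl_v$, where $\Fl_v$ is the flag variety of $\GL_n$ over $\cO$.

\begin{defn}
Let $\cX\subset\Fl\times\Spec(R^{\univ}\widehat\otimes_\cO\Lambda[[u]])$ be the closed subscheme on which
\[(\rho(g)-\chi_{v,i}(g))\Fil_{v,i}\subset\Fil_{v,i-1}\quad\text{for all } v\in S_p,\ g\in\Gamma_v,\ 1\leqslant i\leqslant n.\]
Let $\Spec R$ be its scheme theoretic image under the second projection. Let $\T$ be the quotient of $R$ by the intersection of the kernels of its $\overline\Q_p$-points of arithmetic weight.
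\end{defn}

All the automorphic input that we use is contained in the following known result.

\begin{thm}[Geraghty, Thorne, Allen]\label{input}\
\begin{enumerate}
\item The ring $R$ is finite over $\Lambda$.
\item Every $\overline\Q_p$-point of $\cX$ of arithmetic weight is attached to an ordinary cuspidal automorphic representation.
\item At such a point, a class in $\rH^1(\Gamma,\gh_{\overline\Q_p})$ which is de Rham at all $v\in S_p$ is zero.
\end{enumerate}
\end{thm}

\begin{proof}
Case (H) reduces to case (U) by restriction to a suitable CM quadratic extension and soluble descent. By (TW) and the appendix to \cite{Th12}, the image of $\bar\rho$ over $K(\mu_p)$ is adequate. Hence (ii) is \cite[Thm.~2.4.1]{BLGGT} and (iii) is \cite[Thm.~A]{Al}.

Part (i) follows from \cite[Cor.~8.7]{Th12} by the usual base change, which we recall. It suffices to show that $R/\mathfrak q$ is finite for every prime $\mathfrak q\supset\gm_\Lambda R$. Pass to a soluble totally real extension which preserves (TW), puts us in the setting of \emph{loc.~cit.}, makes $\bar\rho$ trivial at the places above $S$, and has local degrees larger than $N+1$ above $p$. As $R/\mathfrak q$ has characteristic $p$, the representation $\rho\bmod\mathfrak q$ becomes unipotently ramified away from $p$. Above $p$ it gives a point of Geraghty's local ring, because for such local degrees the local flag scheme is $\cO$-flat, with a single irreducible component over each component of the weight space \cite[Lem.~3.11, Prop.~3.14]{Th15}. By the finiteness over the weight algebra proved in \cite[Cor.~8.7]{Th12}, the restriction of $\rho\bmod\mathfrak q$ is therefore constant. Restriction is finite on universal deformation rings \cite[Lem.~1.2.3]{BLGGT}, and the values of the $\chi_{v,i}$ are eigenvalues of $\rho$, so $R/\mathfrak q$ is finite.
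\end{proof}

The ring $R^{\univ}$ is generated by traces. So by (ii), $\T$ is the $\Lambda$-algebra generated by the unramified Hecke operators and the $U$-operators above $p$, acting on the ordinary eigenforms of all weights which are unramified outside $S$ and have the given $\mu$ and residual data. This is the Hecke algebra of the introduction.

\subsection{Equations}
We first need presentations with the right number of relations. The next lemma is an instance of a standard count (compare \cite{Lu}). Fix $v\in S_p$ and let $\bar G$ be the image of $\Gamma_v$ under $\bar\rho$. For a profinite group $G$ surjecting onto $\bar G$, let $G'$ be the quotient of $G$ obtained by replacing $\ker(G\to\bar G)$ with its maximal pro-$p$ quotient. All lifts of $\bar\rho|_{\Gamma_v}$ and of the $\bar\chi_{v,i}$ factor through $\Gamma_v'$. Let $G_v$ be a free profinite group on generators $g_{v,1},\dots,g_{v,m_v}$ surjecting onto $\Gamma_v'$.

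\begin{lemma}\label{local-pres}
The kernel $H$ of $G_v'\to\Gamma_v'$ is generated, as a closed normal subgroup, by $m_v-d_v-1$ elements $r_{v,j}$.
\end{lemma}

\begin{proof}
A simple $\mathbb F_p[[\Gamma_v']]$-module $M$ is a $\bar G$-module. The kernel of $G\to G'$ has no quotient of order $p$, so inflation from $G'$ to $G$ is bijective on $\rH^1(-,M)$ and injective on $\rH^2(-,M)$. Write $h^i=\dim\rH^i(\Gamma_v,M)$. The inflation-restriction sequence and the local Euler characteristic formula give
\[\dim\Hom_{\Gamma_v'}(H,M)\leqslant\big((m_v-1)\dim M+h^0\big)-h^1+h^2=(m_v-d_v-1)\dim M.\]
Hence the maximal semi-simple quotient of $H/H^p[H,H]$ is generated by $m_v-d_v-1$ elements. As $H$ is pro-$p$, Nakayama's lemma and the Burnside basis theorem conclude the proof.
\end{proof}

Let $R^{\loc}$ be the completed tensor product over $v\in S_p$ of the universal lifting rings of the $\bar\rho|_{\Gamma_v}$, with determinant $\mu$ in case (H). A representative of $\rho$ makes $R^{\univ}$ an $R^{\loc}$-algebra. The following is a form of B\"ockle's local-to-global principle \cite{Bo}.

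\begin{lemma}\label{global-pres}
One has $R^{\univ}\simeq R^{\loc}[[x_1,\dots,x_g]]/(f_1,\dots,f_r)$ with $r-g=dN+|S_p|(e+2N)$.
\end{lemma}

\begin{proof}
Put $h^i=\dim\rH^i(\Gamma,\gh_k)$ and $h_v^2=\dim\rH^2(\Gamma_v,\gh_k)$. Take minimal presentations $R^{\univ}=\cO[[x]]/\mathfrak a$ and $R^{\loc}=\cO[[y]]/\mathfrak a_{\loc}$. There are $g=h^1$ variables $x$ and $\sum_v\big(h_v^2+(d_v+1)\dim\gh\big)$ variables $y$. Lift $R^{\loc}\to R^{\univ}$ to $\phi:\cO[[y]]\to\cO[[x]]$.

Obstruction theory embeds the dual of $\mathfrak a/\gm\mathfrak a$ in $\rH^2(\Gamma,\gh_k)$. A linear form which kills $\phi(\mathfrak a_{\loc})$ defines a small extension of $R^{\univ}$ to which all the $\rho|_{\Gamma_v}$ lift. Its class thus lies in the kernel of
\begin{equation}\label{H2-surj}
\rH^2(\Gamma,\gh_k)\to\bigoplus_{v\in S_p}\rH^2(\Gamma_v,\gh_k).
\end{equation}
This map is surjective by Poitou--Tate duality, since $\rH^0(\Gamma,\gh_k^*(1))=0$. So $\mathfrak a$ is generated by $\phi(\mathfrak a_{\loc})$ and $h^2-\sum_vh_v^2$ further elements. Take these elements and the $y_i-\phi(y_i)$ as the $f_i$. Then $r-g=h^2-h^1+(d+|S_p|)(e+2N)$, and $h^1-h^2=d(e+N)$ by the global Euler characteristic formula (see \cite[\S2.3]{CHT} in case (U)).
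\end{proof}

Let $\gn_v\subset\gb_v\subset\gl_n$ be the tautological vector bundles on $\Fl_v$, where $\gb_v$ is the stabilizer of the flag and $\gn_v$ is its nilpotent radical. The bundle $\gb_v/\gn_v$ is canonically trivial, and $\gn_v$ is the cotangent bundle. The anti-canonical bundle $\cL_v=(\det\gn_v)^{-1}$ is a product of Pl\"ucker bundles, hence is globally generated.

\begin{prop}\label{equations}
There exist a power series ring $P_0$ over $\Lambda$ in $b$ variables, a surjection $P_0\to R$, and closed subschemes $\cX\subset Y_0\subset\Fl\times\Spec P_0$ with the following properties.
\begin{enumerate}
\item The scheme $Y_0$ is the zero scheme of a section of $\mathcal E=\bigoplus_v(\gl_n/\gn_v)^{m_v}$, whose partial derivatives with respect to the variables of $P_0$ generate $\mathcal E$.
\item The scheme $\cX$ is the zero scheme in $Y_0$ of a section of a vector bundle $\cV$ of rank $c=b+\dim\Fl-\mathrm{rank}\,\mathcal E$, where $\dim\Fl=N|S_p|$.
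\item On $Y_0$ one has $\omega_{\Fl}\otimes\det\mathcal E\otimes\det\cV\simeq\bigotimes_v\cL_v^{d_v}$. In particular this line bundle is globally generated.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P_0$ be obtained from $\Lambda[[u]]$ by adjoining $x_1,\dots,x_g$ and, for each generator $g_{v,j}$, the $n^2$ variables of a universal matrix $X_{v,j}$ lifting $\bar\rho(g_{v,j})$. These matrices define continuous homomorphisms $X_v:G_v'\to\GL_n(P_0)$. By Lemmas~\ref{local-pres} and~\ref{global-pres}, $R^{\univ}\widehat\otimes\Lambda[[u]]$ is the quotient of $P_0$ by the entries of the $X_v(r_{v,j})-1$, by lifts of the $f_i$, and in case (H) by the $\det X_{v,j}-\mu(g_{v,j})$.

For $\gamma\in G_v'$, view $\chi_v(\gamma)=(\chi_{v,i}(\gamma))_i$ as a section of $\gb_v/\gn_v$, so that $X_v(\gamma)-\chi_v(\gamma)$ is a section of $\gl_n/\gn_v$. Define $Y_0$ by the vanishing of these sections for $\gamma=g_{v,j}$. Differentiating with respect to the entries of the $X_{v,j}$ gives (i).

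On $Y_0$ the section $X_v(\gamma)-\chi_v(\gamma)$ vanishes for all words $\gamma$ in the generators. It then vanishes for all $\gamma$ by continuity, as $\rH^0(Y_0,\gl_n/\gn_v)$ is a finite $P_0$-module. In particular $X_v(r_{v,j})-1$ is a section of $\gn_v$ on $Y_0$. The determinant equations of case (H) hold on $Y_0$ automatically. Hence $\cX$ is the zero scheme of a section of
\[\cV=\cO_{Y_0}^{\,r}\oplus\bigoplus_v\gn_v^{\,m_v-d_v-1}.\]
We have $c=g+\sum_v(e+N+m_vN)$, which equals $r+\sum_v(m_v-d_v-1)N$ by Lemma~\ref{global-pres}. This proves (ii). The exponent of $\cL_v$ in (iii) is $-1+m_v-(m_v-d_v-1)=d_v$.
\end{proof}

We do not claim that the section in (ii) remains regular after specializing the weight.

\section{Tangent spaces and Selmer groups}\label{tangent}

\subsection{Tangent spaces}
Let $\lambda:R\to\II$ be a homomorphism to a domain which is finite over $\Lambda$. Let $B$ be a localization of $\II$, and suppose that $\lambda$ has been lifted to a point of $\cX(B)$. As $\cX$ is projective over $\Lambda$, the $B$-module
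\[\Phi_B=\lambda^*\Omega_{\cX/\Lambda}\]
is finite. For a $B$-module $M$ let $W=\gh\otimes M$, with the adjoint action of $\Gamma$. The flag at $v$ defines $\Gamma_v$-submodules $W_v^+=\gn_v\otimes M$ and $W_v^0=(\gb_v\cap\gh)\otimes M$, and $\Gamma_v$ acts trivially on $W_v^0/W_v^+$. As in \cite[Ch.~3]{Ne}, cochains are required to take values in a finite $\II$-submodule and to be continuous there. Note that $\rH^0(\Gamma,W)=0$, since $\rH^0(\Gamma,\gh_k)=0$.

Given $\Gamma_v$-submodules $U_v\subset(W/W_v^+)^{I_v}$, consider the Selmer complex
\[C_U=\mathrm{Cone}\Big(C^\bullet(\Gamma,W)\oplus\bigoplus_{v\in S_p}C^\bullet(\Gamma_v/I_v,U_v)\to\bigoplus_{v\in S_p}C^\bullet(\Gamma_v,W/W_v^+)\Big)[-1].\]
Write $C(M)$ for the complex obtained with $U_v=W_v^0/W_v^+$. It is an exact functor of $M$.

\begin{lemma}\label{tangent-lemma}
One has $\Hom_B(\Phi_B,M)\simeq\rH^1(C(M))$.
\end{lemma}

\begin{proof}
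The left side is the set of points of the $\Lambda$-scheme $\cX$ with values in $B\oplus M$ which lift $\lambda$. Since $R$ is finite over $\Lambda$, the underlying homomorphism takes values in a complete local ring $\II\oplus M_0$, with $M_0$ finite over $\II$. It gives a deformation $(1+\xi)\rho$, where $\xi$ is a cocycle with values in $W$. The lifts of the flags are the $(1+w_v)\Fil_v$, with $w_v\in W/W_v^0$.

Such a flag is stable if and only if $\xi|_{\Gamma_v}+\partial w_v$ takes values in $W_v^0$. The image of this cocycle in $W_v^0/W_v^+$ is then the variation of the characters $\chi_{v,i}$, so the point lies over $\Lambda$ if and only if this image is unramified. The tuples $(\xi,(w_v))$ satisfying these conditions, taken up to conjugation by $1+W$, form $\rH^1(C(M))$.
\end{proof}

\begin{prop}\label{etale}
Over some open subset of $\Spec\Lambda$ containing all the arithmetic weights, the schemes $\cX$, $\Spec R$ and $\Spec\T$ coincide and are finite \'etale.
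\end{prop}

\begin{proof}
Let $\kappa$ be an arithmetic weight. Choose $\gamma_v\in I_v$ such that the elements $\chi_{v,i}(\gamma_v)$ of $\Lambda$ have distinct values at $\kappa$. Where their differences are invertible, the flags are determined by the eigenspaces of the $\rho(\gamma_v)$. There $\cX\to\Spec R$ is a proper monomorphism with schematically dense image, hence an isomorphism.

Let $x$ be a point above $\kappa$ and let $(\xi,(w_v))$ be a tangent vector to the fibre at $x$. The class of $\xi|_{\Gamma_v}$ comes from a class in $\rH^1(\Gamma_v,W_v^0)$ whose image in $\rH^1(\Gamma_v,W_v^0/W_v^+)$ is unramified. The Hodge--Tate weights of $W_v^+$ are non-zero and have the sign of that of the cyclotomic character, so $\rH^1(\Gamma_v,W_v^+\otimes B_{\mathrm{dR}}^+)=0$. Hence $\xi$ is de Rham, and by Theorem~\ref{input}(iii) we may assume that $\xi=0$. Then $w_v\in(W/W_v^0)^{\Gamma_v}=0$. Thus $R$ is unramified over $\Lambda$ at $x$.

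By Proposition~\ref{equations} we have $\dim R_x\geqslant de$. Since $\Lambda_\kappa$ is regular of dimension $de$, it follows that $R$ is \'etale at $x$. The component of $\Spec R$ through $x$ is then finite and surjective over a component of $\Spec\Lambda$, so points of arithmetic weight are dense in it. Therefore $R_x=\T_x$. As $R$ is finite over $\Lambda$, these properties hold over a neighbourhood of $\kappa$.
\end{proof}

\subsection{Greenberg's Selmer group}
From now on $\lambda:\T\to\II$ is a family and $Q$ is the fraction field of $\II$. By Proposition~\ref{etale}, $R\otimes_\Lambda Q=\T\otimes_\Lambda Q$ is a finite \'etale $Q$-algebra with spectrum $\cX\otimes_\Lambda Q$. Let $1_\lambda$ be its idempotent corresponding to $\lambda$, and let $\T_\II$ be the image of $\T\otimes_\Lambda\II$ in it. For any height one prime $\gP$, the point $\lambda\in\cX(Q)$ extends to $\II_\gP$ by properness. We say that the ordinary flags are \emph{defined over $\II$} if it extends to $\II$.

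\begin{defn}\label{def-sel}
The congruence ideal of $\lambda$ is
\[C^0_\lambda=\lambda(\mathrm{Ann}_{\T_\II}(\ker\lambda))=\{a\in\II\mid a\cdot1_\lambda\in\T_\II\}.\]
For a height one prime $\gP$ put $D=Q/\II_\gP$ and $W=\gh\otimes D$, and let
\[\Sel_\gP(\lambda)=\ker\Big(\rH^1(\Gamma,W)\to\bigoplus_{v\in S_p}\rH^1(I_v,W/W_v^+)\Big).\]
\end{defn}

Let $E_v$ be the quotient of $(W/W_v^+)^{I_v}$ by $W_v^0/W_v^+$. It embeds in $(W/W_v^0)^{I_v}$, which has finite length because the $\II$-valued characters $\chi_{v,i}$ are distinct on $I_v$.

\begin{prop}\label{greenberg}
One has
\[\length\Sel_\gP(\lambda)=\length\Phi_{\II_\gP}\geqslant\sum_{v\in S_p}\length\rH^0(\Gamma_v,E_v).\]
\end{prop}

\begin{proof}
For $U_v=(W/W_v^+)^{I_v}$ one has $\rH^0(C_U)=0$ and $\rH^1(C_U)=\Sel_\gP(\lambda)$. Comparing $C_U$ with $C(D)$ gives an exact sequence
\[0\to\bigoplus_v\rH^0(\Gamma_v/I_v,E_v)\to\rH^1(C(D))\to\Sel_\gP(\lambda)\to\bigoplus_v\rH^1(\Gamma_v/I_v,E_v)\to\rH^2(C(D)).\]
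The two sums are the kernel and the cokernel of an endomorphism of a module of finite length, so they have the same length. By Lemma~\ref{tangent-lemma}, $\rH^1(C(D))$ has the same length as the torsion module $\Phi_{\II_\gP}$. It remains to show that $\rH^2(C(D))=0$, and for this it suffices that $\rH^3(C(\II_\gP))$ and $\rH^2(C(Q))$ vanish.

The groups $\Gamma$ and $\Gamma_v$ have $p$-cohomological dimension at most $2$. So, by Nakayama's lemma, \eqref{H2-surj} remains surjective with $\gh_\II$ in place of $\gh_k$. It also remains so after localizing at $\gP$ and projecting to $\gh/\gn_v$. This gives $\rH^3(C(\II_\gP))=0$. The complex $C(Q)$ then has no cohomology in degrees $0$ and $3$, and none in degree $1$ by Proposition~\ref{etale}. By the global and local Euler characteristic formulas (see \cite[Ch.~5]{Ne} for these coefficients), its Euler characteristic is $-d(e+N)+\sum_vd_v(e+N)=0$. Hence $\rH^2(C(Q))=0$.
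\end{proof}

\section{Residues and congruence ideals}\label{residues}

\subsection{A numerical criterion for projective schemes}
Let $A$ be a complete discrete valuation ring with uniformizer $\varpi$ and fraction field $L$, and let $P=A[[x_1,\dots,x_b]]$. Let $\pi:Y\to\Spec P$ be a projective morphism, where $Y$ is regular of dimension $c+1$ at each closed point. Then $\pi^!P[b]=\omega_Y[c]$ for a line bundle $\omega_Y$.

\begin{thm}\label{criterion}
Let $Z\subset Y$ be the zero scheme of a section $s$ of a vector bundle $\cV$ of rank $c$. Assume that $Z$ is proper over $A$, that $Z_L$ is finite \'etale over $L$, and that $\cK=\omega_Y\otimes\det\cV$ is globally generated. Let $\lambda\in Z(A)$ and $\Phi=\lambda^*\Omega_{Z/A}$. If $t\in P$ vanishes at all points of $Z_L$ other than $\lambda$, then $t(\lambda)\in\Fitt_A(\Phi)$.
\end{thm}

\begin{proof}
We may assume that $t(\lambda)\neq0$. For a bounded complex $\cF$ of coherent sheaves on $Y$ with cohomology supported on $Z$, put $\mathbb D(\cF)=\Hom(\cF,\omega_Y[c])$, morphisms being taken in the derived category. We claim that there is a functorial $P$-linear isomorphism
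\begin{equation}\label{duality}
\mathbb D(\cF)\simeq\Hom_A(\mathrm R\Gamma(Y,\cF),A).
\end{equation}
Indeed, the cohomology of $M=\mathrm R\Gamma(Y,\cF)$ is finite over $A$. Duality for $\pi$ gives $\mathbb D(\cF)=\Hom_P(M,P[b])$ \cite[Thm.~III.11.1]{Ha}. By local duality over $P$ \cite[Thm.~V.6.2]{Ha} this is the Matlis dual of $\rH^1_{\gm_P}(M)=\rH^1_\varpi(M)$. On $\gm_P$-power torsion modules the Matlis dual is $\Hom_A(-,L/A)$, and local duality over $A$ gives \eqref{duality}.

Let $\cC$ be the Koszul complex of $s$, in degrees $-c$ to $0$. Its self-duality gives $\mathbb D(\cC)=\rH^0(Y,\cC\otimes\cK)$. Let $y\in Y$ be the closed point of $\lambda$, and choose a global section $\sigma$ of $\cK$ which generates $\cK_y$. It defines an element of $\mathbb D(\cC)$, hence by \eqref{duality} a linear form
\[\Res_\sigma:\rH^0(Y,\cC)\to A.\]
The local rings of $Y$ at the points of $Z_L$ are regular of dimension $c$, so $\cC[1/\varpi]$ is a resolution of $\cO_{Z_L}$. After inverting $\varpi$, \eqref{duality} therefore becomes
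\[\rH^0(Z_L,\cK)\simeq\Hom_L(\cO(Z_L),L).\]
This isomorphism commutes with $t$, hence with the idempotent $1_\lambda=t/t(\lambda)$.

We now compute the $\lambda$-component of $\Res_\sigma$. The ideal of $\lambda$ in the regular ring $\cO_{Y,y}$ is generated by a regular sequence $\tau_1,\dots,\tau_c$. In a basis of $\cV_y$ write $s_i=\sum_ja_{ij}\tau_j$. The matrix $(a_{ij}(\lambda))$ presents $\Phi$, so its determinant $J$ generates $\Fitt_A(\Phi)$.

Apply $\mathbb D$ to the augmentation $\cC\to\lambda_*A$. On the one hand, by \eqref{duality} the module $\mathbb D(\lambda_*A)$ is free of rank one over $A$, and one of its generators is sent to the linear form $\mathrm{ev}_\lambda$ of evaluation at $\lambda$. On the other hand, $\mathbb D(\lambda_*A)=\Ext^c_{\cO_{Y,y}}(A,\omega_{Y,y})$ is computed by the Koszul complex of $(\tau_j)$. The augmentation lifts to the morphism of Koszul complexes given by the exterior powers of $(a_{ij})$, which is $\det(a_{ij})$ in degree $-c$. So a generator is sent to $\det(a_{ij})$ times a generator of $\cK_y/(s_1,\dots,s_c)\cK_y$. Comparing the two descriptions at the generic point of $\lambda$, we obtain
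\[\mathrm{ev}_\lambda=\epsilon J\cdot1_\lambda\Res_\sigma\quad\text{for some }\epsilon\in A^\times.\]
Finally, $t$ defines an element of $\rH^0(Y,\cC)$, and $1_\lambda t=t$ in $\cO(Z_L)$. Hence $t(\lambda)=\epsilon J\Res_\sigma(t)\in JA$.
\end{proof}

\subsection{The upper bound for the Selmer group}
Let $A$ be the completion of $\II_\gP$ and $L$ its fraction field. Let $R_A$ be the local factor of the finite $A$-algebra $R\otimes_\Lambda A$ through which $\lambda$ factors, and put $\Phi_A=\Phi_{\II_\gP}\otimes A$. As $A$ is flat over $\II$,
\begin{equation}\label{C0A}
C^0_\lambda A=\{\lambda(t)\mid t\in R_A\text{ and }t=\lambda(t)\cdot1_\lambda\text{ in }R_A\otimes_AL\}.
\end{equation}

\begin{prop}\label{upper}
One has $C^0_\lambda A\subset\Fitt_A(\Phi_A)$.
\end{prop}

\begin{proof}
Write $P_0\otimes_\Lambda\II=\II[[x_1,\dots,x_b]]$, translating the variables so that $\lambda(x_i)=0$. The completion of this ring at the prime $(\gP,x_1,\dots,x_b)$ is $P=A[[x_1,\dots,x_b]]$, and $R\otimes_{P_0}P=R_A$. Let $Z\subset Y$ be the base change of $\cX\subset Y_0$ to $P$.

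Then $Z=\cX\otimes_RR_A$ is open and closed in $\cX\otimes_\Lambda A$. So it is proper over $A$, its generic fibre $\Spec(R_A\otimes_AL)$ is finite \'etale, and $\lambda^*\Omega_{Z/A}=\Phi_A$. By Proposition~\ref{equations}(i), at each closed point the equations of $Y$ are part of a regular system of parameters of $\Fl\times\Spec P$. Thus $Y$ is regular of dimension $c+1$, and $\omega_Y=\omega_{\Fl}\otimes\det\mathcal E$ by adjunction. By Proposition~\ref{equations}(iii), $\omega_Y\otimes\det\cV$ is globally generated. As $P$ surjects onto $R_A$, the claim follows from Theorem~\ref{criterion} and \eqref{C0A}.
\end{proof}

\subsection{The lower bound}
Let $B=A$, or let $B=\II$ if the ordinary flags are defined over $\II$. Define $R_B$ as above, and let $L$ now be the fraction field of $B$.

\begin{prop}\label{lower}
Assume that for each $v\in S_p$ at most one of the characters $\chi_{v,i}$ is repeated modulo $\gm_B$, and that it occurs at most three times. Then $\Fitt_B(\Phi_B)\subset C^0_\lambda B$.
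\end{prop}

\begin{proof}
We first write equations for $\cX\otimes_RR_B$. Fix $v$. By the linear independence of characters, and since $p>n$, there is $\gamma\in B[\Gamma_v]$ at which distinct residual characters take distinct values. Hensel's lemma applied to $\rho(\gamma)$ gives a decomposition $R_B^n=V_0\oplus\bigoplus_aV_a$. Here $V_0$ belongs to the repeated character and has rank $0$, $2$ or $3$, and the $V_a$ have rank one.

The projectors are polynomials in $\rho(\gamma)$, so they preserve any ordinary flag over any $R_B$-algebra. Each acts on a given graded piece by an idempotent which is the image of a fixed element of the local ring $R_B$. It therefore acts by $0$ or by $1$, according to the residue of that element. So the flag is determined by the flag it induces on $V_0$.

Choose a basis of $V_0$ adapted to the flag of $\lambda$. As $B$ is infinite, we can change it by a unipotent upper triangular matrix so that the finitely many points of $\Spec(R_B\otimes_BL)$ lie in the big cell around $\lambda$. If $V_0$ has rank $2$, a flag in that cell is the line spanned by $(1,z_{v,1})$. If it has rank $3$, a flag consists of the line spanned by $(1,z_{v,1},z_{v,2})$ and the kernel of the linear form $(y_{v,1},y_{v,2},1)$, subject to
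\[q_v=y_{v,1}+y_{v,2}z_{v,1}+z_{v,2}=0.\]
Written block by block, ordinarity imposes conditions of three kinds:
\begin{itemize}[wide]
\item relations in $R_B$, including the value of the trace of the $V_0$-block of each $\rho(g)$;
\item that the above vector and linear form be eigenvectors of that block, with prescribed eigenvalues $\chi_{v,i}(g)\in R_B$;
\item that given vectors lie in, or given linear forms vanish on, a step of the flag of $V_0$.
\end{itemize}
Each of the resulting equations has degree at most one, and involves either only $z_v$ or only $y_v$. These equations and the $q_v$ define an open subscheme $\cU\subset\cX\otimes_RR_B$ containing the generic fibre, in which $\lambda$ is the origin.

Let $x_1,\dots,x_a$ generate $I=\ker(\lambda:R_B\to B)$, and let $w$ be the column vector formed by the $x_i$, $y_{v,j}$ and $z_{v,j}$. The constant terms of our equations lie in $I$. So these equations, together with the $R_B$-linear relations among the $x_i$, can be written as $\mathcal Mw=0$ in $\cO(\cU)$. All the entries of $\mathcal M$ lie in $R_B$, except for an entry $y_{v,2}$ in the row of $q_v$ and the column of $z_{v,1}$. The matrix $\lambda(\mathcal M)$ presents $\Phi_B$. Every maximal minor $t$ of $\mathcal M$ kills $w$, hence kills $I$, and so $t=\lambda(t)1_\lambda$ in $R_B\otimes_BL$. It remains to show that $t$ lies in the image of $R_B$.

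Expanding along the exceptional entries gives
\[t=\sum_T\pm\Big(\prod_{v\in T}y_{v,2}\Big)\Delta_T.\]
Here $T$ runs over sets of places $v$ whose row $q_v$ occurs in the minor. The determinant $\Delta_T$ has entries in $R_B$; it is obtained by setting the exceptional entries to zero and deleting the rows $q_v$ and the columns $z_{v,1}$ for $v\in T$. For $v\in T$, let $c_1$ and $c_2$ be the columns of $\Delta_T$ belonging to $y_{v,1}$ and $y_{v,2}$. They are non-zero only in the rows of equations of degree one involving only $y_v$. So each entry of $y_{v,1}c_1+y_{v,2}c_2$ is zero or the opposite of the constant term of such an equation, and comes from $R_B$. Replacing $c_2$ with this column multiplies the determinant by $y_{v,2}$. Doing so for all $v\in T$ shows that each term of the sum comes from $R_B$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmA} and~\ref{thmB}]
By Proposition~\ref{greenberg}, the valuation of $\Fitt_A(\Phi_A)$ is the length of $\Sel_\gP(\lambda)$. Theorem~\ref{thmB} thus follows from Propositions~\ref{upper} and~\ref{lower}. For $n\leqslant3$ the hypothesis of Proposition~\ref{lower} always holds, which gives the equality in Theorem~\ref{thmA}.

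Suppose moreover that the flags are defined over $\II$. By Proposition~\ref{equations}(i), the conormal module of $\lambda$ in $Y_0\otimes_\Lambda\II$ is free of rank $c$. By (ii), $\Phi_\II$ is its quotient by $c$ elements, so $\Fitt_\II(\Phi_\II)$ is a principal ideal $J\II$. As $\II$ is normal, Propositions~\ref{lower} and~\ref{upper} give
\[J\II\subset C^0_\lambda\subset\bigcap_\gP J\II_\gP=J\II.\qedhere\]
\end{proof}

\begin{rem}\label{rank4}
For $n\geqslant4$ the closed fibre of $\cX$ can be disconnected. For example, let $\bar\rho|_{\Gamma_v}$ be an extension of $\bar\chi'^{\oplus2}$ by $\bar\chi^{\oplus2}$ given by a general pencil of $2\times2$ matrices. It has exactly two flags with graded pieces $\bar\chi,\bar\chi',\bar\chi,\bar\chi'$. Eigenforms lying over these two flags are congruent, while nothing visible forces their Selmer groups to be non-zero. This is why we do not expect equality in Theorem~\ref{thmB} in general, although we have not constructed a global counterexample.
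\end{rem}

\section{Trivial zeros and CM families}

\subsection{Trivial zeros}
The following extends to all families and all ranks the vanishing of the congruence ideal at an irregular weight one point (compare \cite{BD}).

\begin{cor}\label{trivial-zeros}
Let $\lambda$ be a family and $\gP$ a height one prime. Let $S_\gP$ be the set of $v\in S_p$ such that $\rho|_{\Gamma_v}$ is semi-simple over the residue field of $\gP$. Then
\[\ord_\gP(C^0_\lambda)\geqslant\#\{(v,i,j)\mid v\in S_\gP,\ i<j,\ \chi_{v,i}\equiv\chi_{v,j}\bmod\gP\}.\]
\end{cor}

\begin{proof}
For $v\in S_\gP$ the flag splits modulo $\gP$, so the $\gP$-torsion of $W$ is a direct sum of characters of $\Gamma_v$. Each triple $(v,i,j)$ gives a negative root space on which $\Gamma_v$ acts trivially. These lines are independent modulo $W_v^0$, so their sum embeds in $\rH^0(\Gamma_v,E_v)$. Now apply Proposition~\ref{greenberg} and Theorem~\ref{thmB}.
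\end{proof}

\subsection{The congruence ideal of a CM family}\label{cm}
We are in case (H). Let $K/F$ be a CM extension with complex conjugation $\tau$, in which every $v\in S_p$ splits, and let $\Sigma$ be a set consisting of one place of $K$ above each of them. Let $\psi$ be a finite order character of $\Gal(\overline K/K)$, and take $S$ large enough that $\mathrm{Ind}_K^F\psi$ factors through $\Gamma$.

Let $\Gamma^-\simeq\Z_p^d$ be the Galois group of the anti-cyclotomic tower of $K$, let $\II=\cO[[\Gamma^-]]$, and let $\chi:\Gamma^-\to\II^\times$ be the tautological character. The representation $\mathrm{Ind}_K^F(\psi\chi)$ has constant determinant $\mu=\det\mathrm{Ind}_K^F\psi$. It has ordinary flags defined over $\II$, whose lines are the restrictions of $\psi\chi$ to the places of $\Sigma$.

By class field theory, $\prod_{w\in\Sigma}\cO_{K_w}^\times\to\Gamma^-$ has finite kernel and cokernel, and likewise for $\Sigma^\tau$. So $\II$ is finite over $\Lambda$ and has points of arithmetic weight, which correspond to ordinary theta series. Under the assumptions of Theorem~\ref{thmC}, hypothesis (TW) therefore holds, and by Proposition~\ref{etale} we obtain a family $\Theta_\psi:\T\to\II$.

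Put $\varphi=(\psi/\psi^\tau)\chi^2$. Let $K_\infty$ be the compositum of the anti-cyclotomic tower with the field cut out by $\psi/\psi^\tau$, and let $G=\Gal(K_\infty/K)$. Let $X_\infty$ be the Galois group of the maximal abelian pro-$p$ extension of $K_\infty$ unramified outside $\Sigma$ and $S\setminus S_p$, and put
\[X_\psi=X_\infty\otimes_{\Z_p[[G]],\varphi}\II.\]
Finally, let $\mathrm{Cl}_S^-$ be the minus part of the Galois group of the maximal abelian $p$-extension of $K$ unramified outside $S\setminus S_p$, and let $h_S^-$ be its order.

\begin{proof}[Proof of Theorem~\ref{thmC}]
By Theorem~\ref{thmA} the congruence ideal is principal, so it suffices to compute the length of $\Sel_\gP(\Theta_\psi)$ for each $\gP$. The adjoint representation is the sum of the quadratic character of $K/F$ and of $\mathrm{Ind}_K^F\varphi$. The local conditions respect this decomposition, and Shapiro's lemma gives
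\[\Sel_\gP(\Theta_\psi)=\Hom(\mathrm{Cl}_S^-,D)\oplus\ker\Big(\rH^1(\Gamma_K,D(\varphi))\to\bigoplus_{w\in\Sigma^\tau}\rH^1(I_w,D(\varphi))\Big),\]
where $\Gamma_K\subset\Gamma$ is the subgroup fixing $K$. The first summand has length $\ord_\gP(h_S^-)$.

The group $G$ is abelian and $\varphi$ is residually non-trivial, so $\rH^i(G,D(\varphi))=0$ for all $i$. We claim that also $\rH^1(\bar I_w,D(\varphi))=0$, where $\bar I_w$ is the image of $I_w$ in $G$. If $K_w\neq\Q_p$, then $\bar I_w$ has $\Z_p$-rank at least two, so the elements $\varphi(g)-1$ with $g\in\bar I_w$ do not all lie in $\gP$, and the claim follows. If $K_w=\Q_p$, then $\bar I_w$ has a topological generator $g$, and the group embeds in $D/(\varphi(g)-1)D$, which vanishes as $D$ is divisible.

By inflation-restriction the second summand is therefore $\Hom_G(X_\infty,D(\varphi))=\Hom_\II(X_\psi,D)$. Hence $X_\psi$ is torsion, and this summand has length $\ord_\gP(\mathrm{char}(X_\psi))$.
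\end{proof}

\section*{Glossary of notation}
{\footnotesize\noindent
$\gh$, $e$, $N$ \dotfill adjoint representation, its rank and its number of positive roots, \S\ref{setting}\\
$\Lambda$, $\T$ \dotfill weight algebra and Hecke algebra, \S\ref{deformation}\\
$\cX$, $R$ \dotfill moduli space of ordinary flags and the ring of its image, \S\ref{deformation}\\
$\Phi_B$, $C(M)$ \dotfill cotangent module of $\cX$ at $\lambda$ and Selmer complex, \S\ref{tangent}\\
$C^0_\lambda$, $\Sel_\gP(\lambda)$ \dotfill congruence ideal and Greenberg's Selmer group, Def.~\ref{def-sel}\\
$\Theta_\psi$, $X_\psi$ \dotfill CM family and anti-cyclotomic Iwasawa module, \S\ref{cm}\par}

\end{document}
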